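\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\turn}{\operatorname{turn}}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\La}{\Lambda}
\newcommand{\wLa}{\widetilde{\Lambda}}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The colored Jones polynomial detects torus knots}
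\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a knot in $S^3$ with the same colored Jones polynomials as a torus knot is isotopic to that torus knot. Hence finite type invariants detect every torus knot, and in particular the trefoils. The main step is a proof of the conjecture of Kalfagianni and Tran that the linear term in the degree of the colored Jones polynomial can vanish only when the knot exterior contains an essential annulus.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a knot in $S^3$ and $J_K(n)$ its $n$-th colored Jones polynomial. By \cite{GL,G1}, the lowest degree of $J_K(n)$ equals
\begin{equation}\label{quasi}
a(n)n^2+\beta(n)n+\gamma(n)
\end{equation}
for large $n$, where $a,\beta,\gamma$ are periodic. The Slope Conjecture \cite{G2} relates $a$ to boundary slopes. Kalfagianni and Tran conjectured that $\beta\geq0$ for every nontrivial knot, and that $\beta$ takes the value zero only if the exterior of $K$ contains an essential annulus \cite[Conjecture 5.1]{KT}. This has been checked on families of knots for which \eqref{quasi} can be computed, such as iterated cables of adequate knots \cite{KT}. The difficulty in general is that the extreme terms of a state sum can cancel. In this paper we prove the conjecture for all knots. Our main concern is the case $\beta=0$.

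As an application, we show that each torus knot is determined among all knots by its colored Jones polynomials, and therefore by its finite type invariants. Kalfagianni \cite{K} had derived this from the Strong Slope Conjecture. To our knowledge, no nontrivial knot was known unconditionally to be determined by either family of invariants. (Detection of the unknot by the Jones polynomial is announced in the preprint \cite{CC}, which we do not use.) Baldwin and Sivek proved that Khovanov homology detects the trefoils \cite{BS1} and that the $A$-polynomial distinguishes torus knots from all other knots \cite{BS2}. The expected passage from $J_K$ to the $A$-polynomial is the AJ conjecture, to which counterexamples have been announced in \cite{LLS}.

Our method has a parallel in the work of Boden and Curtis \cite{BC}. They obtain the growth rate of the $SL(2,\CC)$ Casson invariant under surgery by restricting the $\widehat A$-polynomial to a monomial curve and reading off its extreme terms. They also show that a solution is lost from this count when it can be bent along a surface. We read $\beta$ from the extreme terms of a recurrence for $J_K$. After introducing a generic parameter for each edge of a triangulation, we find that only normal surfaces that cannot be deformed contribute. These are connected, and their Euler characteristics bound $\beta$ regardless of cancellation. When $\beta=0$ we obtain a normal annulus, and we choose the triangulation and the recurrence so that this annulus is not boundary parallel.

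Several ideas are borrowed. The operators attached to tetrahedra are those of Dimofte \cite{D}, which quantize the gluing equations of Neumann and Zagier \cite{NZ}. They were related to skein modules by Garoufalidis and Yu \cite{GY} and by Panitch and Park \cite{PP}. Our algebraic argument is modeled on Sabbah's Bernstein polynomials for $q$-difference systems \cite{Sa}, and it uses a compactness argument of Bieri and Strebel \cite{BSt}. The triangulation is a variant of the inflations of Jaco and Rubinstein \cite{JR2}. Lee \cite{L} has associated normal surfaces to certain terms of a state sum for $J_K$.

\section{Preliminaries}

We first fix conventions for the colored Jones polynomial and introduce a measure of growth for solutions of recurrences. We then state the facts we need about triangulations and about the Kauffman bracket.

\subsection{The colored Jones polynomial}
Let $A$ be the variable of the Kauffman bracket and $q=A^4$. We use the zero framing, and normalize $J_K(n)$ so that its value on the unknot is $[n]=(q^{n/2}-q^{-n/2})/(q^{1/2}-q^{-1/2})$. The quotient $J'_K(n)=J_K(n)/[n]$ is multiplicative under connected sum. Taking the mirror image inverts $q$, so statements about lowest degrees give statements about highest degrees. The sequence $J_K$ determines the Alexander polynomial \cite{BG}, and it is determined by the finite type invariants of $K$ \cite{BL}.

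If $C$ is the $(p,s)$-cable of $K$, where $s\geq2$ is the winding number, then
\begin{equation}\label{cable}
J_C(n)=q^{-ps(n^2-1)/4}\sum_{k=-(n-1)/2}^{(n-1)/2}q^{pk(sk+1)}J_K(2sk+1),
\end{equation}
where $k$ increases in steps of one and $J_K(-n)=-J_K(n)$. See \cite[Section 3]{KT}, where the variable is $q^{-1}$.

\subsection{Recurrences and the index}
Let $\KK$ be the algebraic closure of $\CC(A)$ inside the field of Puiseux series in $A$, and let $\val$ be the lowest degree in $q$. We consider sequences in $\KK$ defined for large $n$, and we set $(Ef)(n)=f(n+1)$. Roots of Laurent polynomials are always taken in $\KK^*$.

\begin{definition}
Let $a,\beta\in\QQ$. A sequence $f$ has \emph{index at least $\beta$ at $a$} if $f_a(n)=q^{-an^2}f(n)$ satisfies a recurrence
\begin{equation}\label{index}
P(E)f_a=\sum_i q^{\mu_in}P_i(E)f_a ,
\end{equation}
where the sum is finite, the $\mu_i$ are positive rational numbers, $P,P_i\in\KK[E^{\pm1}]$, $P\neq0$, and every root of $P$ has valuation at least $\beta$.
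\end{definition}

We will repeatedly use the following form of the Artin--Rees lemma.

\begin{lemma}\label{AR}
Let $B$ be a left Noetherian ring and $M\in B$ an element with $MB=BM$. If $U\subset W$ are finitely generated $B$-modules, then $U\cap M^kW\subset MU$ for large $k$.
\end{lemma}

\begin{proof}
The submodules $\{w\in W\mid M^kw\in U\}$ increase with $k$. Once they have stabilized, $M^kw\in U$ implies $M^{k-1}w\in U$.
\end{proof}

\begin{lemma}\label{rules}
Suppose $f$ and $f'$ have index at least $\beta$ at $a$.
\begin{enumerate}
\item[(i)] Every linear combination of $f$ and $f'$ has index at least $\beta$ at $a$.
\item[(ii)] For $\mu\in\QQ$ and integers $s\geq1$ and $n_0$, the sequence $q^{\mu n}f(sn+n_0)$ has index at least $s\beta+2asn_0+\mu$ at $as^2$.
\item[(iii)] If $\val f(n)=an^2+\beta'n+\gamma'$ for all large $n$ in an arithmetic progression, then $\beta'\geq\beta$.
\end{enumerate}
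\end{lemma}

\begin{proof}
All three statements reduce to the case $a=0$.

(i) Let $B$ be generated by $E^{\pm1}$ and $M=q^{n/N}$, with $N$ sufficiently divisible, and put $W=Bf+Bf'$. The product $P$ of the two polynomials on the left of \eqref{index} maps $W$ into $MW$. Thus $\prod_{j=0}^{k-1}P(q^{-j/N}E)$ maps $W$ into $M^kW$, and its roots have valuation at least $\beta$. Apply Lemma \ref{AR} to the submodule generated by the linear combination.

(ii) Multiplication of $f$ by $c^n$ multiplies the roots of $P$ by $c$. Taking $c$ to be a root of unity and using (i), we may replace $f$ by zero outside $n_0+s\ZZ$. Multiply \eqref{index} on the left so that $P$ becomes a polynomial in $E^s$, without changing the valuations of its roots, and restrict to $n_0+s\ZZ$.

(iii) By (ii) we may assume that the progression is $\ZZ$. If $\val\xi\neq\beta'$, then $\val((E-\xi)f)(n)$ again has the form $\beta'n+\text{const}$. So if $\beta'<\beta$, the left side of \eqref{index} has valuation $\beta'n+\text{const}$. The right side has larger valuation for large $n$.
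\end{proof}

\subsection{Annuli and efficient triangulations}
Let $\tau(K)$ be a tubular neighborhood of a nontrivial knot $K$ and let $X$ be its exterior. We call $X$ \emph{anannular} if every properly embedded incompressible annulus is boundary parallel. If $X$ is not anannular, then $K$ is a torus knot, a cable knot or a composite knot \cite[Chapter 15]{BZ}.

\begin{theorem}[Bryant, Jaco and Rubinstein \cite{BJR}]\label{efficient}
If $X$ is anannular, then its interior has an ideal triangulation that is \emph{end-efficient}: the only closed normal surface isotopic to the vertex link is the vertex link itself.
\end{theorem}

\subsection{Tangles with free ends}\label{tangles}
Let $\BB$ be a thickened polygon, with a disc $L_z\subset\partial\BB$ at each vertex $z$. We view these discs from outside $\BB$, and we consider framed tangles whose ends lie in them.

Suppose first that the ends in each disc lie on a horizontal line and have vertical framing. In Kauffman's state model a strand carries $\CC^2$, and a cup or cap is given by $iA\,e_1\otimes e_2-iA^{-1}e_2\otimes e_1$. Pair the ends at $z$ with the covector
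$$e_{i_1}\otimes\cdots\otimes e_{i_d}\longmapsto A^{2\,\mathrm{inv}(i_1,\dots,i_d)}\zeta_{z,i_1}\cdots\zeta_{z,i_d},$$
where $\mathrm{inv}$ counts inversions and $\zeta_{z,1},\zeta_{z,2}$ are variables. This assigns a polynomial $\langle Y\rangle$ to each tangle $Y$. The covector kills cups, so a positive crossing of two adjacent ends multiplies $\langle Y\rangle$ by $A$.

The bracket embeds the skein algebra of the polygon \cite{Mu} in a space of polynomials, since at $A=1$ its basis of crossingless diagrams maps to linearly independent monomials in Pl\"ucker coordinates. The chords $p_e$ of a triangulation commute up to powers of $A$ and generate a quantum torus containing this algebra. If $\eta$ is the flip of a diagonal $d$, then $p_\eta$ is a sum of two monomials, which conjugation by $p_d$ scales by different powers of $A$.

Now put $A=e^\hbar$ and allow the ends to move. Let $x_j$ be their positions and $\theta_j$ the directions of their framings, and define the multivalued function
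$$\Theta=\frac1\pi\sum_{j<j'}\arg(x_j-x_{j'})+\frac3{2\pi}\sum_j\theta_j,$$
where the first sum is over pairs in the same disc. We extend $\langle Y\rangle$ to all positions by requiring that
\begin{equation}\label{normalized}
A^{-\Theta}e^{-i\sum\theta_j/2}\langle Y\rangle
\end{equation}
be constant during any motion of the ends. This is consistent because a half turn of two ends gives $A$ and a full turn of a framing gives $-A^3$.

\begin{lemma}\label{poly}
Let $Y$ consist of arcs $e$, each joining two different discs, and let $Y^k$ be obtained by taking $k_e\geq0$ parallel copies of each. Then
$$\langle Y^k\rangle=\prod_e\Delta_e^{k_e}\sum_{j\geq0}\hbar^jP_j(k),$$
where $\Delta_e\in\CC(\zeta)$ is nonzero and $P_j$ is a polynomial over $\CC(\zeta)$.
\end{lemma}

\begin{proof}
Moving the ends to standard position does not affect the claim. At $\hbar=0$ a crossing is the transposition, and a strand from $z$ to $z'$ contributes a nonzero multiple $\Delta_e$ of $\det(\zeta_z,\zeta_{z'})$. For general $\hbar$, the state sum is obtained from this one by inserting operators $1+O(\hbar)$ on one or two strands. There is one for each cup, cap and crossing, and one for each pair of ends in a disc. A contribution to $\hbar^j$ involves at most $2j$ strands. After division by $\prod\Delta_e^{k_e}$, it depends only on the arcs to which these strands belong and on their order. The number of choices of such strands is a product of binomial coefficients in the $k_e$.
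\end{proof}

\section{Main Results}

We now prove a bound for the index of $J_K$, deduce the conjecture of Kalfagianni and Tran, and apply the result to torus knots.

\subsection{The linear term of the degree}

\begin{theorem}\label{main}
Let $K$ be a nontrivial knot and $a\in\QQ$. Then $J_K$ has index at least $0$ at $a$. If the exterior of $K$ is anannular, then $J_K$ has index at least $\beta$ at $a$ for some $\beta>0$.
\end{theorem}

\begin{corollary}\label{KTconj}
For a nontrivial knot $K$, we have $\beta(n)\geq0$ in \eqref{quasi}. If $\beta(n)=0$ for some $n$, then $K$ is a torus knot or a cable knot.
\end{corollary}

\begin{proof}
Lemma \ref{rules}(iii) gives the inequality, and makes it strict when $X$ is anannular. Since $J'$ is multiplicative, a sum of two nontrivial knots has $\beta=\beta_1+\beta_2+\frac12>0$.
\end{proof}

The proof of Theorem \ref{main} occupies the next five subsections. In \ref{algebra} we show that the lowest root of a suitable recurrence is bounded in terms of an extremal solution of a linear system. In \ref{model} and \ref{operators} we triangulate $S^3$ and show that $J_K$ satisfies such a recurrence. In \ref{surfaces} we turn the extremal solution into a connected surface and the bound into an Euler characteristic. In \ref{annuli} we exclude boundary parallel annuli.

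\subsection{Leading coefficients of recurrences}\label{algebra}
Let $D$ be the $\KK$-algebra with invertible generators $Z_{t,1},Z_{t,2},Z_{t,3}$, for $1\leq t\leq r$, in which generators with different $t$ commute and
\begin{equation}\label{torus}
Z_{t,1}Z_{t,2}=qZ_{t,2}Z_{t,1},\qquad Z_{t,1}Z_{t,2}Z_{t,3}=-1.
\end{equation}
Monomials modulo scalars form a lattice $\Gamma\cong\ZZ^{2r}$, with a unimodular skew form defined by $gg'=q^{\langle g,g'\rangle}g'g$. Set
$$V=D\Big/\sum_tD\,(1-Z_{t,1}-Z_{t,3}^{-1}),$$
and let $\one\in V$ be the class of $1$.

Let $g_{t,s}\in\Gamma$ be the class of $Z_{t,s}$. We call $\om\in\Gamma\otimes\RR$ \emph{admissible} if $\om=\sum_ty_tg_{t,s(t)}$ with all $y_t\geq0$. If the $y_t$ are integers, we put $Z^\om=\prod_tZ_{t,s(t)}^{y_t}$. A vector is \emph{subordinate} to $\om$ if it is a nonnegative combination of those $g_{t,s(t)}$ with $y_t>0$.

Fix a primitive Lagrangian sublattice $\La\subset\Gamma$. An admissible primitive vector $\om\in\La$ is \emph{extremal} if every vector in $\La$ subordinate to it is a multiple of it. Choose monomials $x=x_0,x_1,\dots,x_{r-1}$ giving a basis of $\La$, and commuting monomials $M=p_0,p_1,\dots,p_{r-1}$ with $x_ip_j=q^{\delta_{ij}}p_jx_i$. We write $\om=(\om_0,\dots,\om_{r-1})$ in this basis. Put
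$$\cA=\KK[x_0^{\pm1},\dots,x_{r-1}^{\pm1}],\qquad B=\bigoplus_{j\geq0}\cA M^j,\qquad U=B\one,$$
and let $I=\{P\in\cA\mid P\one\in MU\}$ be the ideal of leading coefficients. Finally, let $\ep\colon\cA\to\KK[x^{\pm1}]$ be any substitution of nonzero scalars for $x_1,\dots,x_{r-1}$.

\begin{proposition}\label{leading}
The ideal $\ep(I)$ is nonzero. If $\xi$ is a root of least valuation of its generator, then there is an extremal $\om\in\La$ with $\om_0>0$ such that $\val\big(\ep(Z^\om)(\xi)\big)\geq0$.
\end{proposition}

We need three lemmas. For $\om\in\La\otimes\RR$, set $V_\om=\sum_{\om\cdot m>0}\cA p^m\one$, where $m\in\ZZ^r$.

\begin{lemma}\label{local}
If $\om$ is not admissible, then $\one\in V_\om$. If $\om$ is admissible and $\om'\in\La$ is subordinate to $\om$, then $(Z^{\om'}-1)\one\in V_\om$.
\end{lemma}

\begin{proof}
Give a monomial $g$ the weight $\langle\om,g\rangle$. Then $V_\om$ is spanned by the $g\one$ of positive weight. The least weight among $1,Z_{t,1},Z_{t,3}^{-1}$ is attained more than once exactly when the $t$-th component of $\om$ is $yg_{t,s}$ with $y\geq0$. If it is attained only once, divide the defining relation by the corresponding term. If the component is $yg_{t,s}$ with $y>0$, the two lowest terms and \eqref{torus} give $Z_{t,s}\one\equiv\one$ modulo $V_\om$. These monomials $Z_{t,s}$ have weight zero, so the congruences can be multiplied.
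\end{proof}

Call $P\in\cA$ \emph{good} if it is a product of monomials and binomials and $\ep(P)\neq0$. The element $P^{(j)}=M^jPM^{-j}$ is obtained by replacing $x$ with $q^{-j}x$, and it is good if $P$ is. Let $e_0=(1,0,\dots,0)$.

\begin{lemma}\label{ball}
There is $R>0$ such that every $p^m\one$ has a good multiple in $\sum_{|m'-e_0|\leq R}\cA p^{m'}\one$.
\end{lemma}

\begin{proof}
For each unit vector $\om$, Lemma \ref{local} gives a relation $P\one\in\sum_{u\in S}\cA p^u\one$, with $S$ finite and $\om\cdot u>0$ for $u\in S$. Here either $P=1$, or $P=Z^{\om'}-1$ with $\om\cdot\om'>0$. Such an $\om'$ exists because the vectors subordinate to $\om$ form a rational cone. By compactness, finitely many of these relations suffice for all unit vectors, with all the inner products just mentioned at least some $\delta>0$.

Suppose $|e_0-m|>R$. Take the relation for the direction of $e_0-m$ and multiply it on the left by $p^m$. If $R$ is large, each $m+u$ is closer to $e_0$ than $m$ is. The coefficient of $p^m\one$ is $1$ or $q^{-\om'\cdot m}Z^{\om'}-1$. The latter is good if $\om'_0\neq0$. If $\om'_0=0$, then $-\om'\cdot m\geq\delta R$, so it is good provided $R$ is large. Now use induction on $|e_0-m|^2$.
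\end{proof}

\begin{lemma}\label{free}
The module $V$ is torsion free over $\cA$.
\end{lemma}

\begin{proof}
A Lagrangian subspace is transverse to some coordinate Lagrangian \cite[\S41]{Ar}. So we can write $\{Z_{t,1},Z_{t,3}^{-1}\}=\{w_t,w_t'\}$ in such a way that the span of the $w'_t$ is transverse to $\La$. Now $V$ is a tensor product over $t$. Its $t$-th factor is presented over $\KK[w_t^{\pm1}]$ by generators $(w_t')^j\one$, for $j\in\ZZ$, each of which is $1-cw_t$ times the preceding one for some power $c$ of $q$. Hence $V$ embeds in $\KK(w_1,\dots,w_r)$, where $w_t'$ acts by rescaling $w_t$ and multiplying by $1-w_t$. In particular $w_t'$ preserves the lexicographic order of vanishing at the origin. Distinct monomials of $\cA$ therefore change this order by distinct amounts, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{leading}]
Let $W=\sum_{|m|\leq R}Bp^m\one$. Lemma \ref{ball} gives a good $P_1$ with $P_1W\subset MW$. Then $\prod_{j=0}^{k-1}P_1^{(j)}$ maps $W$ into $M^kW$, and by Lemma \ref{AR} it lies in $I$ for large $k$. Thus $\ep(I)\neq0$, and the greatest common divisor $h$ of the elements of $I$ is good.

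We first show that $\ep(h)(\xi)=0$. Choose $P\in I$ such that $\ep(P)$ generates $\ep(I)$. The product $Q=\prod_{j=1}^{k-1}P^{(j)}$ maps $MU$ into $M^kU$, and $\ep(Q)(\xi)\neq0$ since $\xi$ has least valuation. By Gauss's lemma, $ch\in I$ for some nonzero $c\in\cA$ not involving $x$. This $c$ is central in $B$. For large $k$, Lemma \ref{AR} gives
$$cQh\one\in cU\cap M^kU\subset cMU.$$
By Lemma \ref{free} we have $Qh\in I$, and so $\ep(h)(\xi)=0$.

It follows that $I$ lies in a prime ideal $\fq_0=(x^\om-c_0)$, where $\om$ is primitive, $c_0\in\KK^*$, and $\ep(x^\om)(\xi)=c_0$. Since $\ep(h)\neq0$, we have $\om_0\neq0$, and we may assume $\om_0>0$. Put $\fq_j=(x^\om-q^jc_0)$, so that $p^m\fq_jp^{-m}=\fq_{j+\om\cdot m}$. Say that $v\in V$ is \emph{negligible at $j$} if for every $k$ there is $s\in\cA\smallsetminus\fq_j$ with $sv\in M^kW$. These elements form an $\cA$-submodule, which contains $v$ whenever it contains $sv$ for some $s\notin\fq_j$. We note three properties.

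(a) \emph{The element $\one$ is not negligible at $0$.} Otherwise Lemma \ref{AR} would give an element of $I$ outside $\fq_0$.

(b) \emph{Given $v$ and $j$, the element $M^iv$ is negligible at $j$ for large $i$.} By Lemma \ref{ball}, $sv\in W$ for some nonzero $s\in\cA$. Then $s^{(i)}M^iv\in M^iW$ and $P_1^{(i)}M^iW\subset M^{i+1}W$. A nonzero element lies in only finitely many of the primes $\fq_l$, so $s^{(i)},P_1^{(i)}\notin\fq_j$ for all large $i$.

(c) \emph{If $v$ is negligible at $j$, then $p^mv$ is negligible at $j'=j+\om\cdot m$.} Indeed $s'p^mv\in M^kp^mW$ for some $s'\notin\fq_{j'}$. By (b), all of $M^kp^mW$ is negligible at $j'$ when $k$ is large.

By (b) and (c), $\one$ is negligible at all sufficiently negative $j$. By (a), the least $j$ at which it is not negligible satisfies $j\leq0$. By (c), all of $V_\om$ is negligible at this $j$. Lemma \ref{local} now shows that $\om$ is admissible and that $Z^{\om'}-1\in\fq_j$ for every $\om'\in\La$ subordinate to $\om$. The only monomials that are constant modulo $\fq_j$ are scalar multiples of powers of $x^\om$, so $\om$ is extremal. Moreover $\fq_j=(Z^\om-1)$, and therefore $\ep(Z^\om)(\xi)=q^{-j}$.
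\end{proof}

\subsection{A triangulation adapted to the knot}\label{model}
Fix $K$ and $a$ as in Theorem \ref{main}, and choose an integer $\varphi$ with $|\varphi+4a|\geq2$. Let $\TT$ be the square grid on the torus with vertex set $(\ZZ/m)^2$, for a large even $m$, triangulated by diagonals. Identify $\TT$ with $\partial X$ so that the rows are meridians and the columns have slope $\varphi$.

Choose an ideal triangulation of $X$, end-efficient if $X$ is anannular, and let $\Sigma$ be the dual spine. Then $X$ is the mapping cylinder of a locally injective map $\partial X\to\Sigma$. Put the graph $G$ dual to $\TT$ in general position, and add its mapping cylinder to $\Sigma$. Since $G$ is connected and fine, all strata of the resulting simple polyhedron are cells. It is dual to a triangulation of $X$ with boundary $\TT$ and no interior vertices. For large $m$, no face of $G$ contains two points with the same image in $\Sigma$. Hence every edge has two distinct endpoints.

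Each tetrahedron meets $\TT$ in a disjoint union of simplices: four vertices, an edge and two vertices, two opposite edges, or a face and a vertex. So the frontier $S_0$ of a regular neighborhood of $\TT$ in $X$ is normal. A closed normal surface in $X$ has weight zero on the added $2$-cells, and hence constant weight on each $2$-cell of $\Sigma$. It is therefore a normal surface of the ideal triangulation. Thus:
\begin{equation}\label{unique}
\parbox{.8\textwidth}{If $X$ is anannular, then $S_0$ is the only closed normal surface in $X$ parallel to $\partial X$.}
\end{equation}

To triangulate $\tau(K)$, cut $\TT$ along row $0$, which we call $C$, and cone the resulting annulus from a new vertex $z_2$. Take another vertex $z_1$ and two edges $\ka_0,\ka$ from $z_1$ to $z_2$. Glue the joins $\ka_0*C$ and $\ka*C$ to each other along $z_1*C$, and to the cone along the lower and upper copies of $z_2*C$, respectively. We now have a triangulation of $S^3$ without loops, in which $K=\ka\cup\ka_0$. Let $r$ be the number of tetrahedra.

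Write $z_3,z_4,z_5$ for the vertices $(0,0),(1,0),(2,0)$ of $C$, and let $t_0=\ka_0*z_3z_4$. In the square $[0,m-1]^2\subset\TT$, let $\Pi_0$ be the comb formed by the bottom strip of height one and the vertical strips $[2i,2i+1]\times[0,m-1]$. Let $\Pi$ be the union of $\Pi_0$ and the faces $z_1z_2z_3$ and $z_2z_3z_4$ of $t_0$. It is a triangulated polygon with \emph{every} vertex of the triangulation on its boundary, and $\ka_0\subset\partial\Pi$. Denote the edges $z_2z_3$ and $z_1z_4$ of $t_0$ by $d$ and $\eta$.

Cutting $S^3$ along $\Pi$ and truncating the vertices gives a thickened polygon $\BB$. The discs $L_z$ are the cut open vertex links. We call the side of $\Pi$ containing $t_0$ the front. Let $\cE$ be the set of edges of $\BB$. It consists of \emph{interior} edges and \emph{boundary} edges, the latter being the edges of $\partial\Pi$ and a front and a back copy of each diagonal. The two copies of a diagonal are called \emph{partners}, and so are $\ka$ and $\ka_0$. We denote a vertex of a link by the name of the corresponding edge.

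For $j=1,2$, we fix an edge path $\rho_j$ from $\ka_0$ to $\ka$ in $L_{z_j}$. The path $\rho_1$ passes through $z_1z_5$, and $\rho_2$ runs along the column through $z_5$. The two paths leave $\ka_0$ in the same face and reach $\ka$ in the same face. The faces along them give $K$ the framing $\varphi$.

\subsection{Recurrences from tetrahedra}\label{operators}
Choose dihedral angles $\alpha(t,e)>0$ with sum $2\pi$ at each interior edge and $\pi$ at each boundary edge. We can choose them, and draw the discs $L_z$ in the plane with smooth sides, so that the following hold.
\begin{enumerate}
\item[(1)] Each $L_z$ is bounded by two horizontal segments and two semicircles, with the front on top. The edges of $\partial\Pi$ are at the two tips. The two copies of a diagonal lie on the horizontal segments, on a common vertical line.
\item[(2)] The angles at the vertices are the $\alpha(t,e)$. The direction $\psi$ at one end of an edge corresponds to $\pi-\psi$ at the other end.
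\item[(3)] Each $\rho_j$ is a horizontal segment missing the vertical lines in (1).
\end{enumerate}
For distinct vertices $u,v$ of a link, fix a real number $a_{uv}=a_{vu}$ giving the direction of the line through them, and put $a_{vv}=0$. Among $\ka$ and the boundary edges we make these choices compatibly. For two partners, the numbers at their two ends have sum $\pi$. Otherwise, sliding $u$ straight to its partner $u'$ carries $a_{uv}$ to $a_{u'v}$.

For $k\in\ZZ^{\cE}$ with $k\geq0$, let $Y^k$ consist of $k_e$ parallel strands along each edge $e$, with constant framing. Define $\Phi(k)$ to be the quantity \eqref{normalized} for $Y^k$, with the following values of the angles. For strands on different edges use $a_{uv}$. For a framing, or for two strands on the same edge, use values at the two ends with sum $\pi$. By Lemma \ref{poly}, $\Phi$ extends to all of $\ZZ^{\cE}$, and any linear identity with coefficients $cA^{\text{linear}(k)}$ that holds for large $k$ holds everywhere. We take the values of $\Phi$ in an algebraic closure of $\CC(\zeta)((\hbar))$, and we embed $\KK$ there by $A\mapsto e^\hbar$.

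Suppose $k\geq0$ vanishes on all interior edges except $\ka$, and put $n=k_\ka+1$. Slide the ends of $\ka$ along $\rho_1$ and $\rho_2$. It becomes a parallel copy of $\ka_0$ with a local knot $K$ of framing $\varphi$. Since cups vanish at the ends, its strands carry a Jones--Wenzl projector. Then slide the back diagonals to the front. We obtain
\begin{equation}\label{value}
\Phi(k)=(-1)^{\varphi(n-1)}A^{\varphi(n^2-1)}J'_K(n)\,\Phi(\bar k),
\end{equation}
where $\bar k$ is the resulting vector of multiplicities, and $\Phi(\bar k)\neq0$.

In a tetrahedron $t$, number the pairs of opposite edges $1,2,3$ counterclockwise as seen from any vertex. Fix one framed point in each of the four link triangles of $t$. The Kauffman relation inside $t$ reads $Y_1+Y_2+Y_3=0$. Here $Y_s$ is $\pm$ a power of $A$ times a tangle of two arcs, with these ends, parallel to the edges of pair $s$. For large $k$, pull one strand from each edge of pair $2$ into $t$, and replace $Y_2$ by $-Y_3$. This defines an operator
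\begin{equation}\label{monomial}
(Z_{t,1}\Phi)(k)=\pm A^{\ell(k+\sigma/2)+c}\,\Phi(k+\sigma)
\end{equation}
on functions of $k$, where $\ell$ is linear, $c$ is constant, and $\sigma$ is $-1$ on pair $2$ and $+1$ on pair $3$. Define $Z_{t,2}$ and $Z_{t,3}$ cyclically. By construction,
\begin{equation}\label{three}
Z_{t,1}Z_{t,2}Z_{t,3}=-1,\qquad(1-Z_{t,1}-Z_{t,3}^{-1})\Phi=0.
\end{equation}

To compute $\ell$ and $c$, regard each side $s$ of a normal disc in $t$ as the parallel side of a link triangle, oriented counterclockwise. Let $\turn(s)$ be the total rotation of its tangent. If $s$ runs from $u$ to $u'$, set
$$\delta_v(s)=a_{u'v}-a_{uv}-(\text{change of }\arg(\,\cdot-v)\text{ along }s)$$
for $v$ in the same link, and $\delta_v(s)=0$ for other $v$. Write $\delta_e(s)$ for the sum over the two ends $v$ of an edge $e$. For a normal disc $Q$, let $\alpha_e(Q)$ be $\alpha(t,e)$ if $Q$ meets $e$ and zero otherwise, and put
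$$\curv(Q)=2\pi-\sum_{\text{corners}}(\pi-\alpha)-\sum_{s}\turn(s),\qquad
\lambda_e(Q)=\alpha_e(Q)+\sum_s\delta_e(s).$$
Both quantities vanish when $Q$ is a triangle, since link triangles are embedded in the plane.

\begin{lemma}\label{constants}
Let $Q$ be the quadrilateral in $t$ disjoint from pair $1$. Then in \eqref{monomial} we have
$$\pi c=\curv(Q),\qquad \pi\ell(e)=\lambda_e(Q)+\pi\sigma(e).$$
The operators $Z_{t,s}$ define an action of $D$ on functions on $\ZZ^\cE$.
\end{lemma}

\begin{proof}
The four sides of $Q$ run from pair $2$ to pair $3$. Put the four ends on these sides, framed by the tangent vectors. Flatten $t$ so that pair $1$ becomes a crossing. The two other tangles, with planar ribbons, are then its smoothings, and pair $2$ gives the $A$-smoothing. So $Z_{t,1}$ is $-A^{-2}$ times the replacement of one smoothing by the other. The ends do not move. Hence the exponent in \eqref{monomial} is $-2$ plus the difference between the two values of $\Theta$ obtained by continuation from $Y^{k+\sigma}$ and from $Y^k$.

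Consider a side $s$ from $u$ to $u'$. Let $\psi$ and $\psi'$ be the values of its tangent direction at $u$ and $u'$ with which these two continuations start. Over the two ends of an edge with dihedral angle $\alpha$, the $\psi$ have sum $\pi-\alpha$ and the $\psi'$ have sum $\pi+\alpha$. The two values of the framing angle differ by $\vartheta=\psi'-\psi-\turn(s)$. The two values of the direction to a stationary strand at $v$ differ by
$$\delta_u(s)-\psi\ \text{ if }v=u,\qquad\delta_{u'}(s)+\psi'\ \text{ if }v=u',\qquad\delta_v(s)\ \text{ otherwise}.$$
This proves the formula for $\ell$.

The direction of a secant of the embedded arc $s$ has a continuous branch, so $\delta_u(s)+\delta_{u'}(s)=-\turn(s)$. The constant $c$ is the value of the exponent at $k=-\sigma/2$. There the number of stationary strands is formally $-\frac12$ at $u$ and $u'$ and zero elsewhere. So $s$ contributes $(3\vartheta-\vartheta)/2\pi$, and summing over the four sides gives $\pi c=\curv(Q)$.

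Replacements in two different tetrahedra can be made simultaneously. Moving the ends used by one of them changes $\Theta$ by the same amount before and after the other. Hence the corresponding operators commute. Finally, the curvatures of the three quadrilaterals in $t$ have sum $2\pi$ less than those of the four triangles. The three constants $c$ therefore have sum $-2$. The first equation of \eqref{three} then forces $Z_{t,1}Z_{t,2}=A^4Z_{t,2}Z_{t,1}$.
\end{proof}

Every monomial $g$ acts by an operator of the form \eqref{monomial}, up to a scalar, and $\ell_g,\sigma_g$ are additive in $g$. Let $\bar\sigma_g$ be obtained from $\sigma_g$ by adding the front and back entries of each diagonal. Define
$$\wLa=\{g\in\Gamma\mid\bar\sigma_g=b(g)(\ka-\ka_0)\text{ for some }b(g)\in\ZZ\}.$$

For $g\in\wLa$, the form $\ell_g$ vanishes on every boundary edge $e$. Indeed, at each end $v$ of $e$ there is a continuous branch $\psi_v$ of $\arg(\,\cdot-v)$ on the link, and we choose the two branches to have sum $\pi$ on corresponding directions. Lemma \ref{constants} then gives
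$$\pi\ell_g(e)=\sum_v\sum_{u\neq v}\sigma_g(u)\big(a_{uv}-\psi_v(u)\big).$$
The partner of $e$, if it has one, contributes zero. The other terms cancel in pairs of partners.

Consequently $\wLa$ acts on functions of the form $f(n)\Phi(\bar k)$, defined where $k$ vanishes on the interior edges other than $\ka$. Conjugate this action by $(-1)^{\varphi(n-1)}A^{\varphi(n^2-1)}q^{an^2}$. An operator \eqref{monomial} with class $g\in\wLa$ and $b=b(g)$ then acts on sequences as
\begin{equation}\label{action}
\pm A^{c-\ell_g(\ka)}A^{\mu(g)(n+b/2)}E^b,\qquad\mu(g)=\ell_g(\ka)+2b(\varphi+4a).
\end{equation}
By \eqref{value} and \eqref{three}, any combination of such monomials that kills $\one\in V$ kills the sequence $f_0(n)=q^{-an^2}J'_K(n)$. We need a refinement, which is what will allow us to control annuli. Let $j(g)$ be the entry of $\sigma_g$ on the front copy of $d$.

\begin{lemma}\label{tilt}
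Suppose a combination $P$ of monomials in $\wLa$ kills $\one$. Then for each $j$, the sum of the terms of $P$ with $j(g)=j$ kills $f_0$.
\end{lemma}

\begin{proof}
Evaluate $P\Phi=0$ at a vector $k$ with large boundary entries, with $k_\ka=n-1$ and $k_\eta=N\geq0$, and with all other entries zero. The edge $\eta$ is parallel to a chord of $\Pi$ that crosses only $d$. Argue as for \eqref{value}, but leave the two copies of $d$ on opposite sides of $\eta$. Up to a common nonzero factor, the term with class $g$ becomes
$$C_gA^{Nm_g}\,p_d^{\,j(g)}p_\eta^N\,p_d^{-j(g)}.$$
Here $C_g$ is the value at $n$ of that term applied to $f_0$, and $m_g$ does not depend on $N$. By the $q$-binomial theorem, $p_\eta^N$ is a sum of $N+1$ nonzero eigenvectors for conjugation by $p_d$, with distinct eigenvalues. For large $N$, the conjugates that occur are therefore linearly independent. So $\sum_{j(g)=j}C_gA^{Nm_g}$ vanishes for all large $N$, and hence for $N=0$.
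\end{proof}

Now set $\La=\{g\in\wLa\mid\mu(g)=0\}$. We check that it is Lagrangian. The entries of $\bar\sigma_g$ have sum zero at each vertex. Such vectors form a lattice of rank $\#\text{edges}-\#\text{vertices}=r$. By \eqref{action}, the kernel of $g\mapsto\bar\sigma_g$ is isotropic. Thus its kernel and image both have rank $r$, and $\wLa$ has rank $r+1$. On $\wLa$ we have $4\langle g,g'\rangle=b(g)\mu(g')-b(g')\mu(g)$, and this cannot vanish identically. So $b$ and $\mu$ are independent, $\La$ is primitive and Lagrangian, and $\wLa=(\La\cap\ker b)^\perp$.

Choose the basis in \ref{algebra} with $b(x)>0$ and $b(x_i)=0$ for $i>0$. Then $M\in\wLa$ and $\mu(M)>0$. Under \eqref{action}, the $x_i$ with $i>0$ act as scalars, and every element of $I$ gives a recurrence of the form \eqref{index} for $f_0$. By Lemma \ref{tilt}, this remains true if the action of each $g$ is multiplied by $A^{j(g)}$, or if each is multiplied by $A^{-j(g)}$.

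\subsection{Surfaces and their Euler characteristics}\label{surfaces}
Let $\om=\sum y_tg_{t,s(t)}\in\La$ be admissible, with $b=b(\om)>0$. We build a surface as in Tollefson's $Q$-theory \cite{To}. Put $y_t$ quadrilaterals disjoint from pair $s(t)$ in each $t$. Their sides form a $1$-chain in each uncut vertex link, and its boundary is given by $\bar\sigma_\om$. This chain is a cycle, except that at $z_j$, for $j=1,2$, it has the boundary of $b\rho_j$. Since the links are spheres, we can add normal triangles so that the total chain is $b\rho_j$ at $z_j$ and zero elsewhere.

Glue the discs across each face, starting with the arcs farthest from the vertex they cut off. In each face along $\rho_j$, the $b$ arcs nearest to $z_j$ on the left of $\rho_j$ remain unglued. The result is a compact surface $F$, whose boundary consists of $b$ copies of $\rho_1$ and $b$ copies of $\rho_2$, occurring alternately.

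Every tetrahedron around $\ka$ has the same number $w$ of corners of $F$ on $\ka$, since on crossing the face along $\rho_1$ and $\rho_2$ we lose $b$ at one end and gain $b$ at the other. These corners fit into $b$ spirals, each of which is a single boundary vertex of $F$. The same holds at $\ka_0$, with a number $w_0$. Remove a thin neighborhood of $K$ and of the corners of faces cut off by the unglued arcs. This is a tubular neighborhood of $K$, and $F$ is properly embedded in its complement.

Each component of $\partial F$ runs monotonically along $K$, with total degree $b$. Going counterclockwise around $\ka$ as seen from $z_j$, a sheet approaches $z_j$, and going counterclockwise around $\ka_0$ it recedes. So the spirals are right-handed along $\ka$ and left-handed along $\ka_0$, and $\partial F$ has slope $\varphi+(w-w_0)/b$.

The intersection $F\cap\Pi$ consists of $w_0$ arcs with one end on $\ka_0$ and some number $\nu$ of arcs with no end on $\ka_0$.

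\begin{lemma}\label{euler}
The constants of the operator $Z^\om$ satisfy
$$\ell_\om(\ka)=2(w-w_0),\qquad c-\ell_\om(\ka)=2\chi(F)-4\nu-2b.$$
In particular, $\partial F$ has slope $-4a$.
\end{lemma}

\begin{proof}
The factors of $Z^\om$ commute, so their constants $c$ add. Triangles contribute nothing to $\curv$ or $\lambda_\ka$. Thus Lemma \ref{constants} gives
$$\pi c=\sum_Q\curv(Q),\qquad\pi\ell_\om(\ka)=\pi b+\sum_Q\lambda_\ka(Q),$$
with sums over all discs of $F$. The terms $\turn(s)$ and $\delta_\ka(s)$ cancel in pairs, except on $\partial F$ and on $\Pi$.

In the second sum, the angles give $2\pi w$. The copies of $\rho_1$ and $\rho_2$ give $-\pi b$, by the choice of $a_{\ka_0\ka}$. The front and back copies of a side in $\Pi$ close up to a loop by means of vertical segments. They contribute $-2\pi$ if this loop encloses $\ka$, which happens exactly when the side ends on $\ka_0$, and they contribute zero otherwise. So $\Pi$ gives $-2\pi w_0$, and $\ell_\om(\ka)=2(w-w_0)$.

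By counting cells, the first sum equals
$$2\pi\chi(F)+\sum_{\text{interior}}(\text{angle}-2\pi)+\sum_{\text{boundary}}(\text{angle}-\pi)-\sum_s\turn(s),$$
where the first two sums run over vertices of $F$. The paths $\rho_j$ are straight, and the only turning on $\Pi$ is $\pi/2$ on each side of a tip. Each of the $w_0+2\nu$ points of $F$ on $\partial\Pi\smallsetminus\ka_0$ therefore contributes $-2\pi$. The $b$ vertices on $\ka_0$ contribute $\pi w_0-\pi b-\pi w_0$ in total, and those on $\ka$ contribute $2\pi w-\pi b$. All other vertices contribute zero. Hence $c=2\chi(F)-4\nu-2b+2(w-w_0)$.

The last assertion follows from $\mu(\om)=0$.
\end{proof}

If $\om$ is extremal, we may take $F$ connected. To see this, note that the quadrilaterals of a component of $F$ define a vector $\om'\in\wLa$ subordinate to $\om$. Then $0=4\langle\om,\om'\rangle=b\,\mu(\om')$, so $\om'\in\La$ and $\om'$ is a multiple of $\om$. As $\om$ is primitive, one component contains all the quadrilaterals and all of $\partial F$. We discard the others.

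Let $y'$ be the number of quadrilaterals in $t_0$ separating $z_1z_3$ from $z_2z_4$, and $y''$ the number separating $\ka_0$ from $z_3z_4$. Then $y'$ counts the arcs of $F\cap\Pi$ that run from $\ka_0$ into $\Pi_0$, and $y''\leq\nu$. The front copy of $d$ lies only in $t_0$, so $j(\om)=\pm(y''-y')$ with a sign independent of $\om$. Modify \eqref{action} by the factor $A^{\pm j(g)}$ that equals $A^{y''-y'}$ on admissible vectors. By Lemma \ref{euler}, $Z^\om$ now acts as
$$\pm A^{2\chi(F)-4\nu-2b+y''-y'}E^b.$$

Apply Proposition \ref{leading} to this action. We obtain a recurrence \eqref{index} for $f_0$ in which either $P$ has no roots, or there is a connected surface $F$ as above such that all roots of $P$ have valuation at least
\begin{equation}\label{bound}
\frac12+\frac{-2\chi(F)+3\nu+y'}{4b}.
\end{equation}
Since $K$ is nontrivial and $\partial F$ is essential, $\chi(F)\leq0$. So $J'_K$ has index at least $\frac12$ at $a$. By Lemma \ref{rules}, multiplication by $[n]$ lowers the bound by $\frac12$. This proves the first statement of Theorem \ref{main}.

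\subsection{Excluding boundary parallel annuli}\label{annuli}
In view of \eqref{bound}, the next result completes the proof of Theorem \ref{main}.

\begin{proposition}
If $X$ is anannular, there is no connected surface $F$ as in \ref{surfaces} with $\chi(F)=\nu=y'=0$.
\end{proposition}

\begin{proof}
Suppose there is one. If it is a M\"obius band we double it, so we may assume that $F$ is an annulus. Its boundary is essential, so it is parallel into $\partial\tau(K)$ across a solid torus $H$. Here $\tau(K)$ is the thin neighborhood used in \ref{surfaces}. Every arc of $F\cap\Pi$ has an end on $\ka_0$, and $F\cap\Pi_0=\varnothing$.

We first show that $F$ lies on the side of $S_0$ containing $K$. Each component of $\Pi$ outside $\tau(K)\cup H$ is a disc attached along a single arc. So a regular neighborhood of $\tau(K)\cup H\cup\Pi$ is again a tubular neighborhood of $K$. In its complement, choose a boundary parallel torus $S$ that minimizes first the number of points on edges and then the number of curves in faces. The torus $S$ is incompressible. Since $F$ is made of normal discs and $\Pi\cup\ka$ is a subcomplex, the usual normalizing isotopies take place in this complement. This is the barrier principle of \cite[Section 3]{JR1}. Hence $S$ is normal.

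If two edges of a face miss $S$, so does the third. Now $S$ misses $\Pi\cup\ka$. Moving along the comb $\Pi_0$, we see that $S$ misses the edges from $z_2$ to the rows $0,\dots,m-1$. Using the faces at $\ka_0$ and then those at $\ka$, it misses all remaining edges at $z_1$ and $z_2$. It then misses all edges of $\TT$. By \eqref{unique}, $S=S_0$ up to normal isotopy, as required.

Next we show that $F\cap\TT$ contains an essential curve. In each tetrahedron of the cone from $z_2$, coorient the discs of $F$ toward $z_2$. This coorients $F\cap\TT$ consistently in the annulus obtained by cutting along $C$. Along any edge, the points directed forward come before the points directed backward. The signed count along either copy of $C$ is $\pm b$, with the same sign, because each copy crosses $\rho_2$ once. All edges of $C$ but one lie in $\Pi_0$, and on the remaining edge the signed count determines the coorientations. So they agree on the two copies of $C$. Thus $F\cap\TT$ has nonzero algebraic intersection with $C$, and it contains essential curves. These are cores of the annulus $F$, which lies in the product region between $\partial\tau(K)$ and $S_0$. By Lemma \ref{euler}, they have slope $-4a$.

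Finally we use a second coorientation. Each disc of $F$ in a tetrahedron of $X$ lies in a region cut off by one disc of $S_0$, and we coorient it toward that disc. These choices agree across faces. Along each edge of $\TT$, the points directed forward again come before those directed backward. With this coorientation $F\cap\TT$ is null homologous, since it bounds the part of $F$ between $\TT$ and $S_0$. Hence two adjacent essential curves are both directed out of the annulus between them.

Column $0$ has slope $\varphi$, and $|\varphi+4a|\geq2$. So it crosses this annulus from side to side at least twice. All its edges but one lie in $\Pi_0$ and miss $F$, so one of these crossings occurs in the interior of a single edge. On that edge a point directed backward precedes a point directed forward, which is a contradiction.
\end{proof}

\subsection{Torus knots}

\begin{theorem}\label{detect}
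Let $T$ be a nontrivial torus knot. If $K$ is a knot in $S^3$ with $J_K(n)=J_T(n)$ for all $n$, then $K$ is isotopic to $T$.
\end{theorem}

\begin{proof}
After taking mirror images if necessary, $T$ is the $(u,v)$-cable of the unknot with $u,v\geq2$. The sum in \eqref{cable}, multiplied by $q^{1/2}-q^{-1/2}$, is
$$\sum_kq^{uvk^2}\big(q^{(u+v)k+1/2}-q^{(u-v)k-1/2}\big).$$
It has a unique lowest term, which occurs at $k=0$ for odd $n$ and at $k=-\frac12$ for even $n$. Hence
\begin{equation}\label{torusdeg}
\val J_K(n)=-uvn^2/4+\gamma(n),
\end{equation}
where $\gamma(n)$ depends only on the parity of $n$. So $K$ is nontrivial, and by Corollary \ref{KTconj} it is the $(p,s)$-cable of a knot $K'$, with $s\geq2$. If $K'$ is trivial, the Alexander polynomial shows that $K$ is $T$ or its mirror image, and the Jones polynomial distinguishes these.

Suppose then that $K'$ is nontrivial. Equation \eqref{cable} gives
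\begin{multline}\label{step}
q^{psn/2}J_K(n+1)-q^{-psn/2}J_K(n-1)\\
=q^{pn/2}J_{K'}(sn+1)-q^{-pn/2}J_{K'}(sn-1).
\end{multline}
Assume first that $ps\neq uv$. By \eqref{torusdeg}, the left side has valuation
$$-uvn^2/4-|ps-uv|\,n/2$$
plus a term depending on the parity of $n$. By Theorem \ref{main}, $J_{K'}$ has index at least $0$ at $-uv/4s^2$. Lemma \ref{rules} then shows that the right side has index at least $-|ps-uv|/2s$ at $-uv/4$. Since $s\geq2$, this contradicts Lemma \ref{rules}(iii).

Thus $ps=uv$. Applying \eqref{step} to $T$, we see that its left side equals $q^{un/2}[vn+1]-q^{-un/2}[vn-1]$, whose valuation is $-(u+v)n/2$ plus a constant. The right side has index at least $-p/2$ at $0$. Therefore $p\geq u+v$.

On the other hand, the Alexander polynomial of the $(p,s)$ torus knot divides that of $K$, which is that of $T$. Its roots are the roots of unity whose order divides $ps$ but neither $p$ nor $s$. Roots of unity of order $u$ or $v$ are not roots of the Alexander polynomial of $T$, so each of $u,v$ divides $p$ or $s$. They cannot both divide $p$, because $s\geq2$. So one of them divides $s$, and $p\leq\max(u,v)$. This is a contradiction.
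\end{proof}

\begin{corollary}
A knot with the same rational finite type invariants as a nontrivial torus knot $T$ is isotopic to $T$.
\end{corollary}

\begin{proof}
The two knots have the same colored Jones polynomials by \cite{BL}.
\end{proof}

\bigskip
Our argument does not prove the Slope Conjecture. The surface $F$ has the predicted slope, but when $\chi(F)<0$ we have not shown that it compresses to an essential surface with nonempty boundary. It would be interesting to do this even for surfaces with $-\chi(F)\leq b$, since that is the case relevant to detecting the figure-eight knot.

\end{document}
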